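\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sh}{\mathrm{Sh}_K(\mathbb C)}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\pf}{\mathrm{pf}}
\DeclareMathOperator{\inv}{inv}
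\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\title[A mass formula for Newton strata]{A mass formula for all Newton strata of a Shimura variety of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Sheng, Zhang and Zuo, the Newton polygon on the good reduction of a quaternionic Shimura curve jumps at a number of points which is an explicit multiple of the Euler characteristic of the complex curve. We extend this to Shimura varieties of abelian type of any dimension, compact or not, with hyperspecial level at any prime or parahoric level at an odd prime. The Euler characteristic of every Newton stratum is that of the complex Shimura variety times an explicit finite sum over the admissible set. We deduce generating series for the Siegel moduli spaces and a product formula for every Ekedahl--Oort stratum.
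\end{abstract}

\maketitle

\section{Introduction}

Let $(\mathbf G,X)$ be a Shimura datum of abelian type with Hodge cocharacter $\mu$, let $p$ be a prime, and let $\cG$ be a parahoric model of $G=\mathbf G_{\Q_p}$. We assume throughout that $p>2$ or that $\cG$ is reductive. For $K=\cG(\Z_p)K^p$ with $K^p$ small enough, the Shimura variety $\mathrm{Sh}_K$ has a canonical integral model (see \cite{Ki}, \cite{KM}, \cite{KPZ}, \cite{DY}). Its geometric special fiber $S$ is the disjoint union of the Newton strata $S^b$, $b\in B(G,\mu^{-1})$. On a quaternionic Shimura curve of PEL type with good reduction there are two strata. The mass formula of Sheng, Zhang and Zuo \cite[Theorem 1.2]{SZZ} counts the points of the closed one:
\begin{equation}\label{curve}
|S^{\mathrm{basic}}|=\tfrac12(1-p^{f})\,\chi(\Sh),
\end{equation}
where $f$ is the degree of the relevant unramified prime of the totally real field. They conjectured the same formula for Shimura curves of Hodge type, and this was settled by Krishnamoorthy and Sheng \cite{KS}. In this paper we read the left side of \eqref{curve} as an Euler characteristic with compact support, and we compute it for every Newton stratum in every dimension.

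Let $\widetilde W$ be the Iwahori--Weyl group of $G$ and $W_K$ the finite subgroup attached to $\cG$, and put $\Adm=W_K\Adm(\mu^{-1})W_K$. An element $w\in\widetilde W$ has a class $[w]\in B(G)$. Both $\widetilde W$ and the Frobenius $\sigma$ act linearly on the rational vector space $V$ underlying the apartment. We put
\begin{equation}\label{mass}
d(w)=\det(1-p\,w\sigma\mid V),\qquad
m(b)=\frac1{\chi(\check X)}\cdot
\frac{\sum_{w\in\Adm,\ [w]=b}\,d(w)^{-1}}{\sum_{u\in W_K}d(u)^{-1}}.
\end{equation}
Here $\check X$ is the compact dual of $X$, so that $\chi(\check X)$ is the number of Weyl conjugates of $\mu$. The denominator is nonzero by \eqref{molien} below.

\begin{theorem}[Theorem \ref{main}]\label{thm1}
For every $b\in B(G,\mu^{-1})$ one has
$$\chi(S^b)=m(b)\,\chi(\Sh).$$
The same holds on each connected component.
\end{theorem}

For quaternionic curves one gets back \eqref{curve}, and Corollary \ref{quat} gives the formula for quaternionic Shimura varieties of any dimension.

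The classical extensions of the Deuring formula to higher dimension count finite sets attached to the basic stratum, such as superspecial points or irreducible components (see \cite{Ek}, \cite{Yu}, \cite{TY}). Cycle classes are computed in \cite{EvdG} and \cite{WZ} for Ekedahl--Oort strata, and in \cite{vdGH} for the supersingular locus. Closer to our question, Kret \cite{Kr} expresses the alternating sum of the cohomology of the basic stratum of certain compact unitary Shimura varieties in automorphic terms, and Kelkar \cite{Ke} gives a stable trace formula for Newton strata. We know of no earlier closed formula for $\chi(S^b)$ in general, even for the supersingular locus of the Siegel moduli space. In the Siegel case the answer involves the series
$$
E_\rho(z)=\exp\sum_{l\ge1,\ l\rho\in\Z}\binom l{l\rho}\frac{z^l}{l(1-p^l)}\qquad(\rho\in\Q,\ 0\le\rho<\tfrac12),
$$
$$
E_{1/2}(z)=\exp\Big(\sum_{l\ge2\text{ even}}\binom l{l/2}\frac{z^l}{2l(1-p^l)}+\sum_{l\ge1}\frac{(2z)^l}{2l(1+p^l)}\Big).
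$$

\begin{theorem}[see \S\ref{examples}]\label{thm2}
Let $S$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $\overline{\mathbb F}_p$, with a fine level structure prime to $p$. Let $b$ be the Newton polygon in which each slope $\rho<\frac12$ has multiplicity $n_\rho$ and the slope $\frac12$ has multiplicity $2n_{1/2}$. Then
$$
\chi(S^b)=\frac{\chi(\Sh)}{2^g}\prod_{i=1}^g(1-p^{2i})\prod_{\rho\le1/2}[z^{n_\rho}]E_\rho(z),
$$
where $[z^n]$ denotes the coefficient of $z^n$.
\end{theorem}

The closed stratum of a Shimura curve is also an Ekedahl--Oort stratum, and \eqref{curve} extends in this direction too. To each Ekedahl--Oort stratum $S_y$ one attaches an $\Fp$-form $H_y$ of a Levi subgroup of $\cG_{\overline{\mathbb F}_p}$, which we recall in \S\ref{examples}.

\begin{theorem}[see \S\ref{examples}]\label{thm3}
Assume that $\cG$ is reductive. Then every Ekedahl--Oort stratum satisfies
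$$
\chi(S_y)=(-1)^{\operatorname{codim}S_y}\,\frac{|\cG(\Fp)|_{p'}}{|H_y(\Fp)|_{p'}}\cdot\frac{\chi(\Sh)}{\chi(\check X)},
$$
where $|\cdot|_{p'}$ is the prime-to-$p$ part of the order.
\end{theorem}

For the superspecial locus of the Siegel moduli space this is Ekedahl's mass formula \cite{Ek}.

The proofs take place on a flag bundle over $S$ with strata $\Fl_w$, $w\in\Adm$. Such bundles were used by Ekedahl and van der Geer \cite{EvdG} and by Wedhorn and Ziegler \cite{WZ}, from whom we also take the use of Frobenius to obtain relations among Chern classes. First, the reduction method of Deligne and Lusztig, in the affine form of G\"ortz, He and Nie, shows that all of $\chi(\Fl_w)$ comes from the single Newton stratum $[w]$. Second, we show that $d(w)\chi(\Fl_w)$ does not depend on $w$. This is an analogue of the dimension formula \cite[Theorem 7.1]{DL}. As in \cite{SZZ}, it rests on the maximality of a Higgs field in characteristic $p$. Third, the common value is found by specializing the Euler class of the generic fiber. We do not treat Shimura varieties which are not of abelian type, nor non-hyperspecial level at $p=2$.

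Section \ref{models} collects what we need about integral models. The three steps occupy \S\S\ref{newton}--\ref{formula}, and \S\ref{examples} contains the explicit cases.

\medskip
\noindent{\bf Notations and Conventions.}
\begin{itemize}
\item[(i)] We put $k=\overline{\mathbb F}_p$, $W=W(k)$ and $L=W[1/p]$. The ring of integers of a sufficiently large finite extension of $L$ is denoted by $O$, and perfection by $(\cdot)^{\pf}$. Chow groups have rational coefficients.
\item[(ii)] $\chi$ is the $\ell$-adic Euler characteristic with compact support. Over $\mathbb C$ it is the topological one. If $Z$ is smooth and proper and $D\subset Z$ is a simple normal crossing divisor, then $\chi(Z\setminus D)=\deg c_{\mathrm{top}}(T_Z(-\log D))$.
\item[(iii)] We fix an Iwahori model $\cI\to\cG$ over $\Z_p$ and a maximal $L$-split torus $A\subset G$, defined over $\Q_p$, whose apartment contains the alcove of $\cI$. Then $V=X_*(A)_\Q$, and translations act trivially on $V$. The reduction $T$ of $A$ is a maximal torus of $\cG_k$. The image $B$ of $\cI_k$ in $\cG_k$ is a Borel subgroup, and $\cI(W)$ is the preimage of $B(k)$. We put $\cB=\cG_k/B$.
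\item[(iv)] $\Adm(\mu)$ consists of the elements lying below some translation $t^\lambda$ in the Bruhat order, where $\lambda$ runs over the conjugates of $\mu$ under the absolute Weyl group. It contains a unique element $\tau$ of length zero.
\item[(v)] An $\cI$-lattice in a $G$-isocrystal over a perfect ring $R$ is a reduction of the underlying $G$-torsor to an $\cI$-torsor over $W(R)$, and similarly for $\cG$. The Frobenius $F$ permutes the lattices. Two $\cI$-lattices have a relative position $\inv\in\widetilde W$ at each geometric point.
\item[(vi)] Let $H$ be a reductive group over $\Fp$ with Weyl group $W_H$, and let $\sigma_H$ be the Frobenius of its based root datum. Molien's formula and the order formula for $H(\Fp)$ give
\begin{equation}\label{molien}
\frac1{|W_H|}\sum_{u\in W_H}\frac1{\det(1-p\,u\sigma_H)}=\frac{\operatorname{sign}\det(1-p\sigma_H)}{|H(\Fp)|_{p'}}.
\end{equation}
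\end{itemize}

\section{Parahoric groups and the reduction of a Shimura variety}\label{models}

Let $\cS$ be a connected component of the integral model over $O$. From now on $S$ denotes its special fiber and $\cS_{\bar\eta}$ its geometric generic fiber. We call $\cS$ \emph{standard} if $(\mathbf G,X)$ is of Hodge type and either $\cG$ is reductive, or $p>2$ and the assumptions of \cite[\S7.1]{KPZ} hold, including the existence of a very good Hodge embedding. The following facts will reduce Theorem \ref{thm1} to the standard case.

\begin{proposition}\label{abelian}
{\rm(i) (\cite{Ki}, \cite{KM}, \cite[\S7.2]{KPZ}; see \cite{SZ}, \cite{DY} for the strata.)} There is a finite \'etale Galois cover $\cS'\to\cS$, where $\cS'$ is standard with the same adjoint Shimura datum and adjoint parahoric. The Newton strata of $S'$ are the preimages of those of $S$, with the same labels in $B(G^{\mathrm{ad}},\mu^{-1})$.

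{\rm(ii) (\cite{Ma}, \cite{Wu}.)} There is a toroidal compactification $\cS\subset\overline\cS$, proper over $O$, which is \'etale locally $C\times\mathbb G_m^r\subset C\times\mathbb A^r$ with $C$ normal and flat over $O$.
\end{proposition}

We write $\partial$ for the boundary, and choose the cone decomposition so that its components do not intersect themselves. \emph{Until Theorem \ref{main} we assume that $\cS$ is standard.} We use the following known properties.

\medskip
(a) \emph{The local model} (\cite{PZ}, \cite[\S3]{KPZ}, \cite{AGLR}). There are a lattice $\Lambda$ in the symplectic representation and tensors $s_\alpha\in\Lambda^\otimes$ whose stabilizer $\cG^\sharp$ is a smooth model of $G$ with neutral component $\cG$. The local model $M$ is the closure of $\check X$ in the Grassmannian of $\Lambda_O$. The scheme $M_k^{\pf}$ is the union of the orbits of the elements of $\Adm(\mu)$ in the Witt vector affine Grassmannian of $\cG$. Such a point $g$ satisfies $p\Lambda_W\subset g\Lambda_W\subset\Lambda_W$ and corresponds to the subspace $g\Lambda_W/p\Lambda_W$. The $A$-fixed points of $\check X$ are indexed by the Weyl conjugates $\lambda$ of $\mu$, and they specialize to the points $t^\lambda$.

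(b) \emph{Demazure varieties} (\cite[\S3]{AGLR}). Let $x\in\Adm(\mu)$ be of minimal length in $xW_K$, with reduced expression $x=s_1\cdots s_m\tau$. Consider the chains of $\cI$-lattices $\cI=\cQ_0,\dots,\cQ_m$ with $\inv(\cQ_{i-1},\cQ_i)\in\{1,s_i\}$. They are parametrized, equivariantly, by the perfection of the equal characteristic Demazure variety $\Sigma$ of the same word. This is an iterated $\mathbb P^1$-bundle with an action of $\cI_k$. Taking the $\cG$-lattice generated by $\cQ_m\tau$ gives an equivariant morphism $\Sigma\to M_k$. It is an immersion on the open cell, which is an orbit with smooth stabilizers.

(c) \emph{The local model diagram} (\cite{Ki}, \cite{KM}, \cite[\S7.1]{KPZ}, \cite[Theorem II]{DHKZ1}). There is a polarized abelian scheme $\cA$ over $\cS$ whose classifying map is unramified. Let $(\cH,\Fil,\nabla)$ be its first de Rham homology. Being unramified means that the Higgs field
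$$\theta:\Fil\otimes(\cH/\Fil)^\vee\longrightarrow\Omega^1_{\cS/O}$$
is surjective. There are tensors $s_{\alpha,\mathrm{dR}}\in\cH^\otimes$, horizontal on the generic fiber. The frames of $\cH$ which carry $s_\alpha$ to $s_{\alpha,\mathrm{dR}}$ form a $\cG^\sharp$-torsor, which has a reduction to a $\cG$-torsor $\cE$. The Hodge filtration defines a smooth equivariant map $q:\cE\to M$.

(d) \emph{Crystalline tensors} (\cite[\S1.3 and Appendix A]{KMS}, \cite[Theorem II]{DHKZ1}). The $F$-isocrystal on $S$ given by the first crystalline homology of $\cA$ carries horizontal $F$-invariant tensors $s_{\alpha,\mathrm{cris}}$. Over a perfect ring they are integral and lift the $s_{\alpha,\mathrm{dR}}$. The frames which carry $s_\alpha$ to $s_{\alpha,\mathrm{cris}}$ and reduce to $\cE$ form a $\cG$-lattice $\cP$. In such a frame, the lattice $F^{-1}\cP$ is the point of $M_k^{\pf}$ given by $q$.

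(e) \emph{The product structure} (\cite{DHKZ2}, extending work of Oort, Mantovan and Hamacher--Kim). Let $J_b$ be the automorphism group of the $G$-isocrystal $b$. It acts on the perfect Igusa variety $\mathrm{Ig}^b$ of level $K^p$, and the quotients by small compact open subgroups are perfectly of finite type. The stabilizers of $k$-points are discrete and, as $K^p$ is neat, torsion free. Let $X(b)$ be the space of $\cG$-lattices $\cP$ in $b$ for which the pair $(F^{-1}\cP,\cP)$ has its relative position in $\Adm$. Then $S^{b,\pf}$, with its lattice $\cP$, is open and closed in $(\mathrm{Ig}^b\times X(b))/J_b$.

(f) \emph{The boundary} (\cite[Chapter III]{FC}, \cite[\S1.3 and Theorem 4.1.5]{Ma}). The triple $(\cH,\Fil,\nabla)$ extends to $\overline\cS$ with logarithmic poles. The complete local ring at a $k$-point of $\partial$ is $R[[t_1,\dots,t_r]]$, with $R$ flat over $O$. On the open set $U$ where $t_1\cdots t_r\ne0$, the scheme $\cA$ is obtained by Mumford's construction from a $1$-motive. This $1$-motive is obtained from a $1$-motive $\cA_0$ over $R$ by multiplying the periods by monomials in the $t_i$. Consequently $(\cH,\Fil)$ is the base change of the de Rham realization of $\cA_0$, and
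$$\nabla=\nabla_0+\sum_i\nu_i\,dt_i/t_i,$$
with $\nu_i$ nilpotent and defined over $R$. Over $U_k^{\pf}$, the $p$-power roots of the $t_i$ identify $\cA[p^\infty]$ with $\cA_0[p^\infty]$, compatibly with the de Rham realizations.

\medskip
We need to carry (c) and (d) to the boundary. A general extension theorem for shtukas is proved in \cite{MW}, but the following elementary statement is enough for us.

\begin{lemma}\label{boundary}
The torsor $\cE$ and the map $q$ extend over $\overline\cS$. The extension of $q$ is smooth, and so is its restriction over every stratum of $\partial$. The map $\theta$ is onto $\Omega^1_{\overline\cS/O}(\log\partial)$. In the notation of {\rm(f)}, the pair $(\cE,q)$ is pulled back from $R$, and $(\cP,F)$ is compatibly pulled back from $R_k^{\pf}$.
\end{lemma}

\begin{proof}
The map $U\to\Spec R$ is faithfully flat. Its fibers are geometrically connected, because $R'[[t_1,\dots,t_r]]$ is a domain for every domain $R'$ finite over $R$.

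Expand a de Rham tensor on $U$ as $\sum_{e\in\Z^r}c_et^e$. Horizontality gives $(e_i+\nu_i)c_e=0$ for all $i$. As $R$ is flat and $\nu_i$ is nilpotent, $c_e=0$ for $e\ne0$. So the tensors are defined over $R$, and in particular they extend to $\overline\cS$. By faithful flatness they define a $\cG^\sharp$-torsor over $R$, and hence over $\overline\cS$. The reduction $\cE$ is given by a section of a finite \'etale cover of the special fiber. By the connectedness of the fibers this section descends to $R_k$, so it extends as well.

The morphism $U\to[\cG\backslash M]$ is regular by (c), and it factors through $\Spec R$. Hence $\Spec R\to[\cG\backslash M]$ is regular, which gives the smoothness assertions. The logarithmic map $\theta$ is the base change of a map of finite $R$-modules. This map is surjective after pull-back to $U$, so it is surjective.

Finally, the Dieudonn\'e module over $U_k^{\pf}$ comes from $R_k^{\pf}$. An $F$-invariant section of a constant isocrystal on a connected perfect scheme is constant. So the crystalline tensors are constant on the geometric fibers, and they descend to $R_k^{\pf}$. Therefore $\cP$ descends too.
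\end{proof}

\section{Dieudonn\'e modules and Newton strata in the flag space}\label{newton}

Let $\overline\Fl=\cE_k/B$. It is a bundle with fiber $\cB$ over the special fiber $\overline S$ of $\overline\cS$. We write $\Fl$ for its restriction to $S$. A point of $\Fl$ over a perfect ring is a point of $S$ together with an $\cI$-lattice $\cQ\subset\cP$. By (a) and (d),
$$\Fl=\coprod_{w\in\Adm}\Fl_w,\qquad \Fl_w=\{\inv(F^{-1}\cQ,\cQ)=w\}.$$
Let $\Fl_w^b$ be the part of $\Fl_w$ over $S^b$. In general it is nonempty for several $b$.

\begin{proposition}\label{vanishing}
If $[w]\ne b$, then $\chi(\Fl_w^b)=0$. Consequently
$$|W_K|\,\chi(S^b)=\sum_{w\in\Adm,\ [w]=b}\chi(\Fl_w).$$
\end{proposition}

\begin{proof}
For any $w\in\widetilde W$, let $X_w(b)$ be the affine Deligne--Lusztig variety of $\cI$-lattices $\cQ$ in $b$ with $\inv(\cQ,F\cQ)=w$. Put
$$\cN_w=(\mathrm{Ig}^b\times X_w(b))/J_b.$$
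The action of $J_b$ on $X_w(b)$ is proper, and every quasi-compact subset is fixed pointwise by an open subgroup. The action is cocompact by \cite{RZ}. By (e), the action on the product is free and $\cN_w$ is the perfection of an algebraic space of finite type. For $w\in\Adm$, the map $\cQ\mapsto F^{-1}\cQ$ identifies $\Fl_w^{b,\pf}$ with an open and closed part of $\cN_w$. We show by induction on $\ell(w)$ that $\chi(\cN)=0$ for every open and closed $\cN\subset\cN_w$ whenever $[w]\ne b$.

Let $s$ be a simple reflection and $w'=sw\sigma(s)$, so that $[w']=[w]$. The reduction of Deligne and Lusztig (\cite[\S1]{DL}, \cite[\S2.5]{GH1}) gives the following, $J_b$-equivariantly.
\begin{itemize}
\item[(1)] If $\ell(w')=\ell(w)$, then $X_w(b)\cong X_{w'}(b)$.
\item[(2)] If $\ell(w')=\ell(w)-2$, then $X_w(b)$ is the disjoint union of a closed and an open part. The closed part is the complement of a section in a perfect $\mathbb P^1$-bundle over $X_{w'}(b)$. The open part is the complement of two disjoint sections in a perfect $\mathbb P^1$-bundle over $X_{sw}(b)$.
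\end{itemize}
Both descriptions pass to the spaces $\cN_w$. By \cite[Theorem A]{HN}, after finitely many moves of type (1), either $w$ has minimal length in its $\sigma$-conjugacy class or a move of type (2) applies.

In the first case $\cI(W)w\cI(W)$ lies in the class $[w]$ by \cite[Theorem 3.5]{He1}, so $X_w(b)$ is empty. In the second case the fibers in (2) are connected, so the two parts of $\cN$ are the preimages of open and closed subspaces $\cN'\subset\cN_{w'}$ and $\cN''\subset\cN_{sw}$. Hence
$$\chi(\cN)=(2-1)\chi(\cN')+(2-2)\chi(\cN'')=0$$
by induction. This proves the first assertion.

It follows that $\chi(\Fl_w)=\chi(\Fl_w^{[w]})$. The higher direct images of $\Q_\ell$ under $\Fl\to S$ are constant, since $\cG_k$ is connected, and $\chi(\cB)=|W_K|$. So $|W_K|\chi(S^b)=\sum_w\chi(\Fl_w^b)$, and the second assertion follows.
\end{proof}

\section{The Higgs field over a Demazure resolution in characteristic $p$}\label{higgs}

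Fix $w\in\Adm$, and write $w^{-1}=xu$ with $u\in W_K$ and $x$ of minimal length in $xW_K$. Then $x\in\Adm(\mu)$ by \cite[Theorem 6.1]{He2}. Choose reduced expressions
$$x=s_1\cdots s_m\tau,\qquad\sigma(u)=s_{m+1}\cdots s_n,$$
and let $\Sigma$ be as in (b). Since its open cell embeds in $M_k$, the action of $\cI_k$ on $\Sigma$ factors through $B$. We put
$$N=\cG_k\times^B\Sigma,\qquad Y=(\cE_k\times_{M_k}N)/\cG_k,$$
where $\cE$ is the extended torsor. Equivariant bundles and classes on $N$ give bundles and classes on $Y$, for which we keep the same notation.

By Lemma \ref{boundary}, $Y$ is smooth and proper of dimension $\dim N$. Moreover $\partial$ and the divisors $D_i=\{\cQ_{i-1}=\cQ_i\}$, $1\le i\le m$, have simple normal crossings. Let $Y^\circ$ be their complement. Away from $\partial$, a point of $Y^{\pf}$ is a point of $S$ with a chain $\cQ_0,\dots,\cQ_m$ such that $\cQ_0\subset\cP$ and $\cQ_m\tau\subset F^{-1}\cP$. The projection $N\to\cB$ gives the map $\cQ_0:Y\to\overline\Fl$, and this map identifies
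\begin{equation}\label{open}
Y^\circ=\bigcup_{u'\in W_K}\Fl_{(xu')^{-1}}.
\end{equation}
The lattice $F(\cQ_m\tau)\subset\cP$ is a second flag. It plays the role of the conjugate filtration.

\begin{lemma}\label{conjugate}
The Gauss--Manin connection induces a connection on the torsor $\cE_Y$, with logarithmic poles along $\partial$. The flag $F(\cQ_m\tau)$ comes from a morphism $\cC:Y\to\overline\Fl$ over $\overline S$, and $\cC$ is horizontal.
\end{lemma}

\begin{proof}
By Lemma \ref{boundary} the flag $F(\cQ_m\tau)$ extends to $Y^{\pf}$. Since $Y$ is normal, it descends to $Y$ as soon as it does so on $Y^\circ$. Horizontality of the tensors and of the flag can also be tested on $Y^\circ$. So we may work over an \'etale affine $\Spec R\to Y^\circ$. By (b) we may assume that $\cE$ has a section over $R$ in which $\cQ_0=\cI$ and $\cQ_m\tau=\dot x\cI$, where $\dot x\in G(L)$ represents $x$.

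Let $\widetilde R$ be a smooth $p$-adic lift of $R$ with a Frobenius lift $\varphi$. The associated map $\widetilde R\to W(R^{\pf})$ is faithfully flat modulo every power of $p$, and
$$\widetilde R[1/p]\cap W(R^{\pf})=\widetilde R.$$
Evaluate the Dieudonn\'e crystal on $\widetilde R$. By (d) its tensors are integral and horizontal, and they define a $\cG^\sharp$-torsor modulo every power of $p$. Lift the chosen section to this torsor. In this frame
$$\nabla=d+\omega,\quad\omega\in\Lie\cG\otimes\widehat\Omega^1_{\widetilde R},\qquad F=\beta\varphi,\quad\beta\in G(\widetilde R[1/p]).$$
Reduction modulo $p$ gives the first assertion.

Put $g=\beta\sigma(\dot x)$. Since $F^{-1}\cP=\dot x\cG$, the element $g$ lies in $\cG(W(R^{\pf}))$, and hence in $\cG(\widetilde R)$. The flag $F(\cQ_m\tau)$ is $gB$, so it is defined over $R$. The horizontality of $F$ reads $d\beta+\omega\beta=\beta\,\varphi^*\omega$, that is,
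$$g^{-1}dg+g^{-1}\omega g=\sigma(\dot x)^{-1}(\varphi^*\omega)\,\sigma(\dot x).$$
We must show that this form has values in $\Lie B$ modulo $p$. The form $\varphi^*\omega$ is divisible by $p$, and $\cG$ and $B$ are stable under $\sigma$. So it suffices to show that $\Lie B$ contains the image $\mathfrak n$ of $\dot x^{-1}(p\Lie\cG_W)\dot x$ in $\operatorname{End}(\Lambda_k)$. This image makes sense because $p\Lambda_W\subset\dot x\Lambda_W\subset\Lambda_W$.

For $\zeta\in\Lie\cG_W$ choose $h\in\cG(W)$ with $h\equiv1+p\zeta \pmod{p^2}$. Then $h$ lies in $\cI(W)$ and acts trivially on $M_k$. The cell $\cI x\cI/\cI$ injects into $M_k$, so $\dot x^{-1}h\dot x\in\cI(W)$. Modulo $p$ this element is $1+\dot x^{-1}p\zeta\dot x$. Thus the affine space $1+\mathfrak n$ is contained in $B$, and therefore $\mathfrak n\subset\Lie B$.
\end{proof}

There is a tautological equivariant map $\cE_Y\to N$. Composing the horizontal lift of vector fields with its differential, we obtain
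$$\kappa:T_Y(-\log\partial)\longrightarrow T_N.$$
The next result takes the place of the maximal Higgs field of \cite[Theorem 1.1]{SZZ}.

\begin{proposition}\label{maximal}
The map $\kappa$ is an isomorphism. The map $(\cC,\cQ_0):Y\to[\cG_k\backslash(\cB\times\cB)]$ is smooth, and so is its restriction to every stratum of $\partial+D_1+\dots+D_m$.
\end{proposition}

\begin{proof}
The two bundles have the same rank. Let $v$ be a vector in a fiber with $\kappa(v)=0$. The composite of $\kappa$ with the differential of the map from $N$ to the Grassmannian is the Higgs field. By the surjectivity of $\theta$, the vector $v$ kills the image of $\Omega^1_{\overline S}(\log\partial)$ in $\Omega^1_Y(\log\partial)$. The quotient by this image is $\Omega^1_{Y/\overline S}$, so $v$ is tangent to a fiber of $Y\to\overline S$. This fiber is a closed subscheme of $N$. The connection is pulled back from $\overline S$, so $\kappa$ restricts on its tangent space to the differential of the inclusion. Hence $v=0$.

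Now consider $(\cC,\cQ_0):\cE_Y\to\cB\times\cB$ at a point over a given stratum. Since $\kappa$ is onto, every vector tangent to the $\cG_k$-orbit in $N$ is the image of a horizontal lift. These lifts are tangent to the stratum, because they are logarithmic along $\partial$ and the $D_i$ are $\cG_k$-stable. As $\cC$ is horizontal, they map onto $0\oplus T_\cB$. The vertical vectors of the torsor map onto the first factor. So the differential along the stratum is surjective.
\end{proof}

Let $\Gamma$ be the variety of sequences $(\cC_m,\dots,\cC_n)$ of points of $\cB$ in which $(\cC_{i-1},\cC_i)$ has relative position $1$ or $s_i$. Let $D_i=\{\cC_{i-1}=\cC_i\}$ for $m<i\le n$. We define
$$Z=Y\times_{[\cG_k\backslash(\cB\times\cB)]}[\cG_k\backslash\Gamma]$$
by the conditions $\cC_m=\cC$ and $\cC_n=\cQ_0$. By Proposition \ref{maximal}, $Z$ is smooth and proper of dimension $n$, and $\partial+D_1+\dots+D_n$ has simple normal crossings. On the complement of this divisor one has $\inv(\cQ_0,\cQ_m\tau)=x$ and $\inv(\cQ_m\tau,F^{-1}\cQ_0)=u$. So the complement is $\Fl_w$.

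\begin{theorem}\label{constant}
The number $c=d(w)\chi(\Fl_w)$ does not depend on $w\in\Adm$.
\end{theorem}

\begin{proof}
\emph{Step 1: relations among divisor classes.} A flag or an $\cI$-lattice $\cQ$ determines a $T$-torsor, and hence a Chern class $\xi(\cQ)\in V\otimes\mathrm{CH}^1$. Here we use that perfection does not change rational Picard groups. Let $\xi_i^-$ and $\xi_i^+$ be the classes of $\cQ_{i-1}$ and $\cQ_i$ if $i\le m$, and of $\cC_{i-1}$ and $\cC_i$ if $i>m$.

Let $a_i$ be the weight of $T$ on the tangent line at the base point of the $\mathbb P^1$ of type $s_i$. Then $s_i$ acts on $V$ by $z\mapsto z-\langle a_i,z\rangle a_i^\vee$. The relative tangent bundle of the $i$-th $\mathbb P^1$-bundle has class $\langle a_i,\xi_i^+\rangle$. Put $\eta_i=\langle a_i,\xi_i^+\rangle-D_i$. We claim that
\begin{equation}\label{step}
\eta_iD_i=0,\qquad \xi_i^+=s_i\xi_i^-+a_i^\vee D_i=\xi_i^-+a_i^\vee\eta_i.
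\end{equation}
These identities come from the $T$-equivariant Chow rings of $\Sigma$ and of the fiber of $\Gamma$ over the base point of $\cB$, so they can be checked at the fixed points. At a fixed point on $D_i$ one has $\xi_i^+=\xi_i^-$ and $D_i=\langle a_i,\xi_i^-\rangle$. At a fixed point off $D_i$ one has $\xi_i^+=s_i\xi_i^-$ and $D_i=0$. In both cases \eqref{step} holds.

Next, $F$ identifies the $T$-torsor of $\cC$ with the Frobenius pull-back of the $T$-torsor of $\cQ_m\tau$. By Lemma \ref{boundary} this isomorphism extends across $\partial$. Therefore
\begin{equation}\label{frob}
\xi(\cC_m)=p\,\sigma\tau^{-1}\xi(\cQ_m),\qquad\xi(\cC_n)=\xi(\cQ_0).
\end{equation}

\emph{Step 2: the Euler class.} By Proposition \ref{maximal} one has in $K_0(Z)$
$$T_Z(-\log\partial)=T_N+T_\Gamma-T_{\cB\times\cB}=T_{N/\cB}+T_{\Gamma/\cB},$$
where $\Gamma$ maps to $\cB$ by $\cC_m$. The total Chern class of the right side is
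$$\prod_i(1+\eta_i+D_i)=\prod_i(1+\eta_i)(1+D_i).$$
Adding a logarithmic pole along $D_i$ divides it by $1+D_i$. Hence
$$\chi(\Fl_w)=\deg(\eta_1\cdots\eta_n).$$

\emph{Step 3: replacing $\eta_i$ by $D_i$.} For $I\subset\{1,\dots,n\}$ put $r_i=s_i$ if $i\in I$ and $r_i=1$ otherwise, and set
$$
e_I=\deg\prod_{i\in I}\eta_i\prod_{i\notin I}D_i,\qquad
h_I=r_n\cdots r_{m+1}\,\sigma\tau^{-1}\,r_m\cdots r_1,\qquad d_I=\det(1-ph_I).
$$
The operator $h_I$ has finite order on $V$, so $d_I\neq0$. We claim that $d_Ie_I$ is independent of $I$.

Let $j\notin I$ and $I'=I\cup\{j\}$. Put
$$\gamma=\prod_{i\in I}\eta_i\prod_{i\notin I'}D_i,\qquad z^\pm=\deg(\gamma\,\xi_j^\pm)\in V.$$
For $i\ne j$, \eqref{step} gives $\gamma\xi_i^+=r_i\gamma\xi_i^-$. Follow the closed chain $\cQ_0,\dots,\cQ_m,\cC_m,\dots,\cC_n=\cQ_0$ from the end of the $j$-th step round to its beginning, using these relations and \eqref{frob}. This gives $z^-=phz^+$, where $h$ is a cyclic rotation of the word $h_I$ and $s_jh$ is a cyclic rotation of $h_{I'}$. Now \eqref{step} for $i=j$ gives
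$$(1-ps_jh)z^+=e_I\,a_j^\vee,\qquad(1-ph)z^+=e_{I'}\,a_j^\vee.$$
The operator $(1-ps_jh)(1-ph)^{-1}$ differs from the identity by a map with image in $\Q a_j^\vee$. So it multiplies $a_j^\vee$ by its determinant, which is $d_{I'}/d_I$. Thus $d_Ie_I=d_{I'}e_{I'}$, as claimed.

For $I=\{1,\dots,n\}$ one has $h_I=\sigma u^{-1}x^{-1}=\sigma w$, so $d_Ie_I=d(w)\chi(\Fl_w)$. For $I=\emptyset$, the transversal intersection $D_1\cap\dots\cap D_n$ is the variety $Z$ attached to $\tau^{-1}$, which is the finite set $\Fl_{\tau^{-1}}$. Hence $d(w)\chi(\Fl_w)=d(\tau^{-1})\,|\Fl_{\tau^{-1}}|$.
\end{proof}

\section{The mass formula for the Newton strata}\label{formula}

It remains to express the constant $c$ of Theorem \ref{constant} through the generic fiber. If $\cG$ is reductive one can simply sum over $w$, since then $\chi(S)=\chi(\cS_{\bar\eta})$. At a general parahoric level these two numbers differ, and we use the following argument, which covers both cases.

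\begin{proposition}\label{normalization}
One has $\displaystyle|W_K|\,\chi(\cS_{\bar\eta})=c\,\chi(\check X)\sum_{u\in W_K}d(u)^{-1}$.
\end{proposition}

\begin{proof}
We use equivariant Chow groups \cite{EG} and the specialization map \cite[\S20.3]{Fu}, applied to the approximations of the Borel construction over $O$. Specialization commutes with flat pull-back, and it preserves degrees on proper schemes. For $z\in\mathrm{CH}_0^T(M_k)=\mathrm{CH}_0^B(M_k)$ put
$$\varepsilon(z)=\deg\big(c_{\mathrm{top}}(T_{\overline\Fl/\overline S})\cap q^*z\big),$$
where $q^*$ is the pull-back along the smooth map $\overline\Fl\to[B\backslash M_k]$.

Let $e=c_{\mathrm{top}}(T_{\check X})\cap[\check X]\in\mathrm{CH}_0^G(\check X)$, and let $e_k\in\mathrm{CH}_0^{\cG_k}(M_k)$ be its specialization. On the generic fiber of $\overline\cS$, the Higgs field maps the logarithmic tangent bundle to the bundle associated with $T_{\check X}$. By Lemma \ref{boundary} this map is injective on fibers, so it is an isomorphism. Hence $\chi(\cS_{\bar\eta})$ is the degree of the pull-back of $e$, and therefore of the pull-back of $e_k$ to $\overline S$. Since $\chi(\cB)=|W_K|$, we get
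$$\varepsilon(e_k)=|W_K|\,\chi(\cS_{\bar\eta}).$$
As an $A$-equivariant class, $e$ is the sum of the fixed points of $\check X$, because both have the same restriction to each fixed point. By (a) it follows that $e_k=\sum_\lambda[t^\lambda]$ in $\mathrm{CH}_0^T(M_k)$.

Fix $\lambda$, let $x$ be the element of minimal length in $t^\lambda W_K$, and form $\Sigma$ and $Y$ as in \S\ref{higgs}. The class $\eta_1\cdots\eta_m$ vanishes at all fixed points of $\Sigma$ except the one in the open cell, where it is the Euler class of the tangent space. So it is the class of that point, and its push-forward to $M_k$ is $[t^\lambda]$. By Proposition \ref{maximal}, the class $c_{\mathrm{top}}(T_\cB)\,\eta_1\cdots\eta_m$ on $Y$ is the top Chern class of $T_Y(-\log(\partial+D_1+\dots+D_m))$. The projection formula, \eqref{open} and Theorem \ref{constant} now give
$$\varepsilon([t^\lambda])=\chi(Y^\circ)=\sum_{u\in W_K}\frac c{d(u^{-1}t^{-\lambda})}=\sum_{u\in W_K}\frac c{d(u)}.$$
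Summing over the $\chi(\check X)$ values of $\lambda$ proves the proposition.
\end{proof}

We now drop the assumption that $\cS$ is standard.

\begin{theorem}\label{main}
Let $\cS$ be a connected component of the integral model of a Shimura variety of abelian type, where $p>2$ or $\cG$ is reductive. Then $\chi(S^b)=m(b)\chi(\cS_{\bar\eta})$ for all $b\in B(G,\mu^{-1})$.
\end{theorem}

\begin{proof}
If $\cS$ is standard, Proposition \ref{vanishing} and Theorem \ref{constant} give
$$|W_K|\,\chi(S^b)=c\sum_{w\in\Adm,\ [w]=b}d(w)^{-1},$$
and we conclude by Proposition \ref{normalization}.

In general, note that $m(b)$ depends only on the adjoint data. Indeed $\Adm$, $W_K$ and $B(G,\mu^{-1})$ map bijectively to their adjoint versions, and the center multiplies all $d(w)$ by the same factor. Let $\pi:\cS'\to\cS$ be as in Proposition \ref{abelian}, with Galois group $\Delta$. In characteristic zero, $\chi(\cS'_{\bar\eta})=|\Delta|\chi(\cS_{\bar\eta})$. So it suffices to show that
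\begin{equation}\label{cover}
\chi(\pi^{-1}\Omega)=|\Delta|\,\chi(\Omega)\quad\text{for every locally closed }\Omega\subset S.
\end{equation}

We use an argument of Deligne (see \cite{Il}). Let $\overline\cS{}'$ be the normalization of $\overline\cS$ in $\cS'$. In the charts of Proposition \ref{abelian} (ii) the generic points of $C$ have characteristic zero. By the relative Abhyankar lemma \cite[XIII, 2.3 and 5.5]{SGA1}, the cover is split near each $k$-point of $\partial$ by adjoining roots of order prime to $p$ of the boundary coordinates. So the stabilizers in $\Delta$ of the points of $\overline\cS{}'_k$ have order prime to $p$.

Let $1\ne\delta\in\Delta$. If the order of $\delta$ is a power of $p$, then $\delta$ has no fixed point on the proper scheme $\overline\cS{}'_k$. Its trace on $H_c^*(\pi^{-1}\Omega)$ is then zero by the Lefschetz--Verdier formula. Otherwise the prime-to-$p$ part of $\delta$ is nontrivial and has no fixed point on $\pi^{-1}\Omega$, and the trace is zero by \cite[Theorem 3.2]{DL}. Averaging over $\Delta$ gives \eqref{cover}.
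\end{proof}

\section{Quaternionic varieties, Siegel varieties and Ekedahl--Oort strata}\label{examples}

We compute with the adjoint group. The number $m(b)$ is the product of the corresponding numbers for the $\Q_p$-simple factors, and a factor on which $\mu$ is trivial contributes $1$. If $\cG$ is reductive, then $\Adm$ consists of the elements $t^{-\lambda}u$, where $\lambda$ is a Weyl conjugate of $\mu$ and $u\in W_K$.

For a quaternionic Shimura variety, the factor at an unramified prime where the quaternion algebra splits is $\operatorname{Res}_{\Q_{p^f}/\Q_p}\mathrm{PGL}_2$. We take hyperspecial level, and suppose that $\mu$ is nontrivial at $r\ge1$ of the $f$ embeddings. For $0\le j<r/2$ let $b_j$ be the class with slopes $j/f$ and $(r-j)/f$.

\begin{corollary}\label{quat}
For this factor one has
$$m(b_j)=\frac{1+p^f}{2^r}\binom rj,\qquad m(\mathrm{basic})=\frac{1-p^f}2+\frac{1+p^f}{2^{r+1}}\binom r{r/2},$$
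where the last term is omitted for odd $r$. The case $r=1$ is \eqref{curve}.
\end{corollary}

\begin{proof}
Here $V=\Q^f$, $W_K=\{\pm1\}^f$, and $\sigma$ permutes the coordinates cyclically. Let $\epsilon(u)$ be the product of the entries of $u$. Then $d(t^{-\lambda}u)=1-\epsilon(u)p^f$. So the elements with $\epsilon(u)=\pm1$ contribute the fraction $(1\pm p^f)/2$ of $\sum_ud(u)^{-1}$. If $\epsilon(u)=-1$, then $u\sigma$ fixes no nonzero vector, and $t^{-\lambda}u$ is basic for all $\lambda$. If $\epsilon(u)=1$, then $u$ is $\sigma$-conjugate to $1$ in $W_K$. Of the $2^r$ values of $\lambda$, exactly $2\binom rj$ then give $b_j$, and the others give the basic class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $V=\Q^g$ with trivial action of $\sigma$, the group $W_K$ consists of the signed permutations, and $\lambda\in\{\pm\frac12\}^g$. By \eqref{molien},
$$m(b)=2^{-g}\prod_{i=1}^g(1-p^{2i})\cdot\frac1{2^gg!}\sum_{[t^{-\lambda}u]=b}d(u)^{-1}.$$
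Decompose $u$ into signed cycles. On $l$ given letters there are $2^ll!/(2l)$ cycles of length $l$ of each sign.

A negative cycle contributes the factor $1+p^l$ to $d(u)$. It gives the slope $\frac12$ with multiplicity $2l$ for all $2^l$ choices of $\lambda$ on its letters. A positive cycle contributes the factor $1-p^l$. For $j<l/2$, it gives the slopes $j/l$ and $1-j/l$, each with multiplicity $l$, for $2\binom lj$ choices of $\lambda$. If $l$ is even, the remaining $\binom l{l/2}$ choices give the slope $\frac12$. The exponential formula now yields the series $E_\rho$.
\end{proof}

\begin{remark}
For $g=2$ put $v=-\chi(\Sh)/4$. Theorem \ref{thm2} gives the Euler characteristic
$$\big((p-1)(p^2+1)-(p^2-1)^2\big)v$$
for the supersingular locus. This agrees with its known geometry (see \cite{KO}, \cite{Yu2}). There are $(p-1)(p^2+1)v$ superspecial points, and their complement consists of $(p^2-1)v$ projective lines, each with $p^2+1$ points removed.
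\end{remark}

Finally let $\cG$ be reductive. In the standard case the Ekedahl--Oort strata $S_y$ are the images of the $\Fl_y$, where $y\in\Adm$ has minimal length in $W_Ky$, and $\dim S_y=\ell(y)$ (see \cite{HR}). In general they are obtained by descent along the cover of Proposition \ref{abelian} (see \cite{SZ}). Let $J$ be the largest set of simple reflections of $W_K$ with $y\sigma(J)y^{-1}=J$. The group $H_y$ is the $\Fp$-form of the Levi subgroup of type $J$ on whose based root datum the Frobenius acts by $y\sigma$.

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{cover} we may assume that $\cS$ is standard. By \cite[Theorem 4.1.2]{GH2}, the partial flags $\cQ$ of type $J$ for which $(F^{-1}\cQ,\cQ)$ has relative position $W_JyW_{\sigma(J)}=W_Jy$ form a variety which maps bijectively to $S_y$. Their refinements to full flags make up $\bigcup_{u\in W_J}\Fl_{uy}$. Hence, by Theorem \ref{constant},
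$$|W_J|\,\chi(S_y)=c\sum_{u\in W_J}d(uy)^{-1}.$$
Apply \eqref{molien} to $H_y$ here, and to $\cG_{\Fp}$ in Proposition \ref{normalization}. This gives the formula of the theorem, with the sign of $d(y)/d(1)$ in front.

For $h$ of finite order, $\det(1-ph)$ has the sign of $\det(-h)$. So the sign in question is $\det(y\mid V)$. The element $t^{-\mu}$ acts trivially on $V$, has length $\dim S$, and lies in the same coset of the affine Weyl group as $y$. Therefore $\det(y\mid V)=(-1)^{\dim S-\ell(y)}$.
\end{proof}

\end{document}
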